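\documentclass[10pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\EE}{\mathbf{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\id}{\mathbf{1}}
\newcommand{\bS}{\boldsymbol{S}}
\newcommand{\bs}{\boldsymbol{s}}
\newcommand{\bu}{\boldsymbol{u}}
\newcommand{\bsig}{\boldsymbol{\sigma}}
\newcommand{\XF}{X_{\rm F}}
\newcommand{\lF}{\lambda_{\rm F}}
\newcommand{\lmax}{\lambda_{\max}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\sP}{\mathsf{P}}
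\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title[Strong convergence with large coefficients]{The optimal coefficient dimension for strong convergence of random permutations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The norm of a noncommutative polynomial of independent random permutation matrices of dimension $N$, restricted to the complement of the constant vector, converges to its value in the regular representation of the free group. We determine how fast the dimension $D$ of the matrix coefficients may grow: convergence holds uniformly over polynomials of bounded degree if and only if $\log D=o(N\log N)$. The theorem of Chen, Garza-Vargas, Tropp, and van Handel applies when $D=o(N)$, and the largest previously known range, due to Bordenave and Collins, was $\log D\le(\log N)^{2-o(1)}$.

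The proof resamples a small fraction of one permutation. An outlier eigenvector would survive this operation and would retain a record of the edges that were removed. We show that the outlier eigenspace of the resampled model cannot hold such a record.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

Let $\bS^N=(S_1^N,\ldots,S_d^N)$ be independent uniformly random permutation matrices of dimension $N$, restricted to the orthogonal complement of the constant vector, and let $\bs=(s_1,\ldots,s_d)$ be the generators of the free group in its regular representation. Bordenave and Collins \cite{BC19} proved that $\bS^N$ \emph{converges strongly} to $\bs$: if $P$ is a noncommutative polynomial in these variables and their adjoints, with coefficients in $\mathrm{M}_D(\CC)$, then
\begin{equation}
\label{eq:strong}
	\|P(\bS^N)\|=(1+o(1))\,\|P(\bs)\|\quad\text{with probability }1-o(1).
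\end{equation}
This theorem contains Friedman's theorem on random regular graphs \cite{Fri08}, and it underlies the construction of hyperbolic surfaces with near-optimal spectral gap \cite{HM23}. See \cite{vH25} for a survey.

Much more can be deduced from \eqref{eq:strong} when $P$ and $D$ are allowed to vary with $N$. For Gaussian and Haar unitary matrices, the question of how large $D$ can be goes back to Pisier \cite{Pis14}, and it gained further importance through the work of Hayes \cite{Hay22} on the Peterson--Thom conjecture. For those ensembles, strong convergence holds when $D=e^{o(N)}$ \cite{CGV24} and can fail when $D=e^{O(N^2)}$ \cite{Pis14}. To our knowledge, the intermediate range is open.

Far less was known for permutations. The main theorem of Chen, Garza-Vargas, Tropp, and van Handel \cite[Theorem 3.9]{CGTV24} bounds the probability of an outlier by a multiple of $D/N$, and so gives \eqref{eq:strong} when $D=o(N)$. Bordenave and Collins \cite[Theorem 1.4]{BC24} reached $\log D\le(\log N)^{2-o(1)}$ by the moment method. The problem of extending the range of \cite{CGTV24} is raised in \cite[Remark 3.11]{CGTV24}.

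Here we find the exact range.
\begin{itemize}[leftmargin=*]
\item For fixed accuracy and degree, we replace the factor $D/N$ in the bound of \cite{CGTV24} by $1/N$ for all $D\le e^{\delta N\log N}$, where $\delta>0$ is a constant. In particular, \eqref{eq:strong} holds whenever $\log D=o(N\log N)$.
\item For every $\delta>0$, we construct a polynomial of degree one with $D\le e^{\delta N\log N}$ whose norm is too large by a fixed factor at \emph{every} tuple of permutations.
\item It follows that every $2d$-regular graph on $n$ vertices has lifts of order $O(\frac{\log n}{\log\log n})$ with near-optimal new eigenvalues that can be sampled with $O(\log n)$ random bits.
\end{itemize}
The proofs do not use any earlier strong convergence theorem. As usual, the difficulty lies in the upper bound on the norm; the lower bound is treated in Appendix \ref{sec:lower}.

\subsection*{Organization of this paper}

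Section \ref{sec:outline} describes the method, and section \ref{sec:main} states the results. Section \ref{sec:basic} collects some tools. Section \ref{sec:deloc} shows that outliers are delocalized, and section \ref{sec:resample} uses resampling to reduce the problem to a compression of a single random permutation. Sections \ref{sec:masterI} and \ref{sec:masterII} bound such compressions. These ingredients are combined in section \ref{sec:proof}, and section \ref{sec:opt} proves optimality.

\subsection*{Notation}

We write $[N]=\{1,\ldots,N\}$, and $\mathbf{S}_N$ for the symmetric group. A vector $v\in\CC^D\otimes\CC^N$ is viewed as a family $(v_x)_{x\in[N]}$ of vectors in $\CC^D$. The coordinate projection onto $V\subseteq[N]$ is $\id_V$, and $1^\perp\subset\CC^N$ is the space of vectors with zero sum. The top of the spectrum of a self-adjoint operator is $\lmax$. If $Y$ acts on $\CC^D\otimes\CC^n$, then $Y_l$ is the operator on $\CC^D\otimes(\CC^n)^{\otimes p}$ that acts as $Y$ on $\CC^D$ and the $l$th factor. Tensor products with identities are usually suppressed.

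\section{Outline}
\label{sec:outline}

This section is informal, and the proofs do not depend on it. By linearization, it suffices to consider a self-adjoint polynomial of degree one. We denote it by $X$ when it is evaluated at the permutations, and by $\XF$ in the limiting model. An \emph{outlier} is a nontrivial eigenvalue of $X$ that exceeds $\lmax(\XF)$ by a fixed amount.

\subsection{Prelude: trace methods}

Both \cite{BC24} and \cite{CGTV24} bound the probability of an outlier by an expected trace. An outlier can have multiplicity $D$, so such a bound is useful only if the outliers that it counts have probability $o(1/D)$.

There are two obstructions. Small dense subgraphs, called tangles, create outliers with probability of order $1/N$. These can be removed by conditioning, as in \cite{Fri08,BC24}. However, the graph also splits into two nearly disconnected halves with probability $e^{-O(N)}$, and conditioning on local properties does not exclude this event. To pass $D=e^{O(N)}$, we must therefore condition on global information about the graph.

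\subsection{The resampling approach}

We will condition on an entire copy of the model, and take an expected trace only over one auxiliary permutation.

\subsubsection*{\bf Step 1: delocalization}
With probability $1-O(\frac1N)$, every small set of vertices spans barely more edges than a forest. This implies that no vector in the outlier eigenspace has appreciable mass on a small set, whatever the coefficients may be. It is the only place where tangles are dealt with.

\subsubsection*{\bf Step 2: resampling}
Suppose that $v$ is an outlier eigenvector. An exact identity writes $\|v\|^2$ as a sum over edges of a correlation between the contributions to $v$ from the two sides of the edge. We shuffle a small constant fraction of the edges by a uniformly random permutation $\pi$. A local correction turns $v$ into a vector in the outlier space of the new graph, and this vector is still correlated across the \emph{old} edges. Thus the permutation matrix of $\pi$ has a large compression to the new outlier space. But the new graph is independent of $\pi$.

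\subsubsection*{\bf Step 3: compressions of a random permutation}
We view the compression as a multiplication operator on $L^2(\mathbf{S}_m)$, where $m\asymp N$ is the number of shuffled edges. Delocalization makes this operator small on polynomials of degree at most $p\asymp N$. This controls its moments up to order $p$, and proves strong convergence for $\log D=o(N)$.

\subsubsection*{\bf Step 4: the last logarithm}
Delocalization alone cannot give more. If $\gamma_1,\ldots,\gamma_m$ are anticommuting self-adjoint unitaries of dimension $2^{m/2}$, then the vectors $(\gamma_x\varphi)_{x\in[m]}$ form a perfectly delocalized subspace, on which a typical permutation has a compression of order one.

Outlier spaces have a further property that excludes this example. Step 3 applies simultaneously to all coefficients of dimension at most $N^{1/3}$. Together with a de Finetti argument, this shows that $\|\frac1N\sum_{l\le N}\Pi_l\|\le N^{-b}$ for the outlier projection $\Pi$ and some $b>0$. We deduce that each increase of the degree in $L^2(\mathbf{S}_m)$ costs a negative power of $N$. Reaching degree $p$ then costs $e^{-cN\log N}$, which is what is needed.

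\subsection{Related work}

Resampling by switchings and comparison with the Green function of a tree are central to the local laws for random regular graphs \cite{BHY19,HY24} and for lifts of a fixed graph \cite{HX26}. We apply these devices to a single eigenvector, and do not estimate the resolvent of the finite graph. Treating concentrated vectors by edge counts and spread vectors by a probabilistic estimate goes back to Kahn and Szemer\'edi \cite{FKS89}. The inequality that we use on each edge in Step 1 is the one behind Lehner's formula \cite{Leh99}.

Creation and annihilation operators on Fock spaces are used to prove matrix concentration inequalities in the recent work \cite{BKNPW26}. In Step 4 we compare the degree-raising operator on $L^2(\mathbf{S}_m)$ with such a creation operator. Our de Finetti lemma follows the measurement-based approach of Brand\~ao and Harrow \cite{BH17}. The linearization lemma is due to Pisier \cite{Pis18}; see also \cite{BC24}.

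\section{Main results}
\label{sec:main}

\subsection{Preliminaries}

Fix $d\ge2$. Let $\mathbf{F}_d$ be the free group with generators $g_1,\ldots,g_d$, identity $e$, and word length $|\cdot|$. We put $g_{i+d}=g_i^{-1}$, and define $i^*$ by $g_{i^*}=g_i^{-1}$ for $1\le i\le 2d$.

\begin{defn}
Let $\bsig=(\sigma_1,\ldots,\sigma_d)$ be independent and uniform in $\mathbf{S}_N$, and put $\sigma_{i+d}=\sigma_i^{-1}$. They define an action $x\mapsto wx$ of $\mathbf{F}_d$ on $[N]$. We set
$$
	(U_wv)_x=v_{wx},\qquad U_i=U_{g_i},\qquad S_i^N=U_i|_{1^\perp}.
$$
The limiting operators are given by $(s_iv)_g=v_{g_ig}$ on $l^2(\mathbf{F}_d)$.
\end{defn}

The \emph{graph} of $\bsig$ has an edge $(x,\sigma_ix)$ for each $x\in[N]$ and $i\le d$. A \emph{polynomial} is an element $P$ of $\mathrm{M}_D(\CC)\otimes\CC[\mathbf{F}_d]$, and its degree is the largest length of a word in its support. We write $P(\bu)$ for its value at a $d$-tuple of unitaries $\bu$.

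\subsection{Strong convergence with large coefficients}

\begin{thm}
\label{thm:main}
For every $d\ge2$, $q\ge1$, and $\varepsilon>0$, there exist $\delta,C>0$ with the following property. If $N\ge2$ and $P$ is a polynomial of degree at most $q$ with coefficients of dimension $D\le e^{\delta N\log N}$, then
$$
	\PP\Big[\,\big|\|P(\bS^N)\|-\|P(\bs)\|\big|>\varepsilon\|P(\bs)\|\Big]\le\frac{C}{N}.
$$
\end{thm}

The order $\frac1N$ cannot be improved: it is attained by the adjacency matrix of the random $4$-regular graph \cite[Theorem 3.6]{CGTV24}. The range of $D$ is also optimal.

\begin{thm}
\label{thm:opt}
Let $0<\delta\le1$. For all sufficiently large $N$, there is a nonzero self-adjoint polynomial $P$ of degree one with $D\le e^{\delta N\log N}$ such that
$$
	\|P(\bS^N)\|\ge(1+10^{-5}\delta^4)\,\|P(\bs)\|
$$
for every realization of the permutations.
\end{thm}

Since coefficients can be padded with zeros, the two theorems give the following characterization.

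\begin{cor}
For a sequence of positive integers $D_N$, the following are equivalent.
\begin{enumerate}[leftmargin=*,label=\arabic*.]
\item $\log D_N=o(N\log N)$.
\item $\|P_N(\bS^N)\|/\|P_N(\bs)\|\to1$ in probability for every sequence of nonzero polynomials $P_N$ of bounded degree with coefficients of dimension $D_N$.
\end{enumerate}
\end{cor}

\begin{rem}
Our results concern the dependence on $D$ at fixed accuracy. We do not track the dependence of the constants on $\varepsilon$, and we do not improve the polynomial rates of convergence that \cite{CGTV24,CGV24} obtain for fixed $D$. Nor do we treat other representations of $\mathbf{S}_N$.
\end{rem}

\subsection{Short lifts of large graphs}

By Petersen's theorem, the adjacency matrix of a $2d$-regular graph on $n$ vertices can be written as $\sum_{i\le d}(B_i+B_i^*)$ with permutation matrices $B_i$. Then $\sum_{i\le d}(B_i\otimes U_i+B_i^*\otimes U_i^*)$ is the adjacency matrix of an $N$-lift. Its \emph{new} eigenvalues are those on $\CC^n\otimes1^\perp$.

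\begin{cor}
For every $\varepsilon>0$ there exists $C=C(d,\varepsilon)$ such that, if $N\log N\ge C\log n$, all new eigenvalues of this lift have absolute value at most $2\sqrt{2d-1}+\varepsilon$ with probability at least $1-\frac CN$.
\end{cor}

\begin{proof}
The limiting operator has norm $2\sqrt{2d-1}$ by Fell's absorption principle and Kesten's theorem. Apply Theorem \ref{thm:main}.
\end{proof}

\section{Basic tools}
\label{sec:basic}

From now on, we fix $0<\varepsilon\le1$ and put $K=2d+1$. Unless stated otherwise, $C$ denotes a constant that depends only on $d$ and $\varepsilon$, and $o(1)$ denotes a quantity that vanishes as $N\to\infty$ uniformly in the coefficients. Since our probability bounds have the form $C/N$, we may assume that $N$ is large.

\subsection{Linearization}

\begin{defn}
A \emph{pencil} of dimension $D$ is a family $A_0,\ldots,A_{2d}\in\mathrm{M}_D(\CC)$ with $A_0=A_0^*$, $A_{i^*}=A_i^*$, and $\|A_i\|\le1$ for all $i$. We associate with it the operators
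$$
	X=A_0+\sum_{i=1}^{2d}A_i\otimes U_i,\qquad
	\XF=A_0+\sum_{i=1}^{2d}A_i\otimes s_i,
$$
and write $X^0$ for the restriction of $X$ to $\CC^D\otimes1^\perp$, and $\lF=\lmax(\XF)$.
\end{defn}

Both operators have norm at most $K$, and $-1\le\lF\le K$. If $h$ is a univariate polynomial of degree $\ell$, then
\begin{equation}
\label{eq:expand}
	h(X)=\sum_{|w|\le\ell}c_w\otimes U_w,\qquad\text{where }c_w\text{ is the }(e,w)\text{ entry of }h(\XF).
\end{equation}

\begin{lem}[Pisier]
\label{lem:lin}
For every $q$ there exist $C',\varepsilon'>0$, depending only on $d,q,\varepsilon$, with the following property. For every polynomial $P$ of degree at most $q$ with $\|P(\bs)\|=1$, there is a pencil of dimension at most $C'D$ with $\lF=1$ such that
$$
	|\lmax(X^0)-1|\le\varepsilon'\quad\Longrightarrow\quad\big|\|P(\bS^N)\|-1\big|\le\varepsilon.
$$
\end{lem}

\begin{proof}
Replacing $P$ by $\big(\begin{smallmatrix}0&P\\P^*&0\end{smallmatrix}\big)$ preserves norms, and makes $P(\bu)$ self-adjoint with symmetric spectrum for every $\bu$. The coefficients of $P$ have norm at most $\|P(\bs)\|=1$. If $q=1$, we are done.

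Otherwise, let $B$ be the ball of radius $\lceil q/2\rceil<q$ in $\mathbf{F}_d$. Write $P=\sum_{g,h\in B}a_{gh}\otimes g^{-1}h$ by dividing each coefficient equally among the pairs $(g,h)$ that represent its word. The block matrix $a$ is self-adjoint and $\|a\|\le|B|$. Let $Q$ be the product of $(a+|B|)^{1/2}$ with the column $(h)_{h\in B}$. Then $Q^*Q=P+|B|^2$, so
$$
	\|Q(\bu)\|^2=\|P(\bu)\|+|B|^2\quad\text{for all }\bu.
$$
Pad $Q$ with zeros to make it square, divide it by $(1+|B|^2)^{1/2}$, and use induction on the degree.
\end{proof}

\subsection{The resolvent of the tree}
\label{sec:tree}

Fix a pencil and $\lambda>\lF$. The operator $\XF$ lives on the tree with edges $(g,g_ig)$. Let $G$ be the $(e,e)$ entry of $(\lambda-\XF)^{-1}$. Let $G_i$ be the $(g_i,g_i)$ entry of the resolvent at $\lambda$ of the compression of $\XF$ to the component of $\mathbf{F}_d\setminus\{e\}$ that contains $g_i$. These matrices are positive definite. Put
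$$
	\Gamma_i=G_iA_i^*,\qquad\Sigma_i=A_iG_iA_i^*.
$$
The Schur complement formula gives
\begin{equation}
\label{eq:schur}
	G^{-1}=\lambda-A_0-\sum_{j=1}^{2d}\Sigma_j,\qquad G_i^{-1}=G^{-1}+\Sigma_{i^*}.
\end{equation}
It also shows that the block of $(\lambda-\XF)^{-1}$ on the edge $(e,g_i)$ is
\begin{equation}
\label{eq:edge}
	\cG_i=\begin{pmatrix}G_{i^*}^{-1}&-A_i\\-A_i^*&G_i^{-1}\end{pmatrix}^{-1}.
\end{equation}
Both diagonal entries of $\cG_i$ equal $G$, and computing its lower left entry in two ways yields $\Gamma_iG=G\Gamma_{i^*}^*$.

\begin{lem}[Edge identity]
\label{lem:identity}
There are matrices $M_1,\ldots,M_d$, depending only on the pencil and $\lambda$, with the following property. If $Xv=\lambda v$ and
$$
	f_{x,i}=G_{i^*}^{-1}v_x-A_iv_{\sigma_ix}\qquad(x\in[N],\ 1\le i\le2d),
$$
then
$$
	\|v\|^2=\re\sum_{i=1}^d\sum_{x\in[N]}\langle f_{x,i},M_if_{\sigma_ix,i^*}\rangle.
$$
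For $\lambda\in[\lF+\varepsilon,K]$, the matrices $M_i,\cG_i,\cG_i^{-1}$ and their derivatives in $\lambda$ have norm at most $C$.
\end{lem}

\begin{proof}
Put $\beta_{x,i}=Gf_{x,i}$ and $\alpha_{x,i}=v_x-\beta_{x,i}$. Writing $y=\sigma_ix$ and using \eqref{eq:schur},
\begin{equation}
\label{eq:alpha}
	\alpha_{x,i}=G(A_iv_y-\Sigma_iv_x)=G\Gamma_i^*f_{y,i^*}=\Gamma_{i^*}\beta_{y,i^*}.
\end{equation}
The first expression and the eigenvalue equation give $\sum_i\alpha_{x,i}=v_x$.

Let $\Delta_i=-\partial_\lambda\Sigma_i$ and $\Delta=1+\sum_j\Delta_j$. Differentiating \eqref{eq:schur} gives $\partial_\lambda G_i^{-1}=\Delta-\Delta_{i^*}$, and therefore
\begin{equation}
\label{eq:Delta}
	\Delta_i=\Gamma_i^*(\Delta-\Delta_{i^*})\Gamma_i.
\end{equation}
Abbreviating $\alpha=\alpha_{x,i}$ and $\beta=\beta_{x,i}$, we have
\begin{align*}
	\|v\|^2&=\re\sum_{x,i}\big(\langle v_x,\Delta\alpha\rangle-\langle v_x,\Delta_iv_x\rangle\big)\\
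	&=\sum_{x,i}\big(\langle\alpha,(\Delta-\Delta_i)\alpha\rangle-\langle\beta,\Delta_i\beta\rangle+\re\langle\beta,(\Delta-2\Delta_i)\alpha\rangle\big).
\end{align*}
By \eqref{eq:alpha} and \eqref{eq:Delta}, the first term at $(\sigma_ix,i^*)$ cancels the second term at $(x,i)$. The third term is $\re\langle f_{x,i},N_if_{\sigma_ix,i^*}\rangle$ with $N_i=G(\Delta-2\Delta_i)G\Gamma_i^*$. The identity follows with $M_i=N_i+N_{i^*}^*$. The norm bounds hold because the $r$th derivatives of $G$ and $G_i$ have norm at most $r!\,\varepsilon^{-r-1}$.
\end{proof}

\subsection{Typical permutations}

Put $\eta_0=\varepsilon/(4K+4)$, and choose $\kappa_0>0$ so that $e2^d\kappa_0^{\eta_0/2}\le\frac12$.

\begin{defn}
The tuple $\bsig$ is \emph{typical} if the following hold.
\begin{enumerate}[leftmargin=*,label=(T\arabic*)]
\item Every set $V$ of at most $\kappa_0N$ vertices spans at most $(1+\eta_0)|V|$ edges.
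\item Every $w\ne e$ with $|w|\le L:=\frac{\log N}{2\log K}$ has at most $\sqrt N$ fixed points.
\end{enumerate}
\end{defn}

\begin{lem}
\label{lem:typical}
The tuple $\bsig$ is typical with probability at least $1-C/N$.
\end{lem}

\begin{proof}
Let $j=\lfloor(1+\eta_0)k\rfloor+1$. The probability that some set of $k$ vertices spans at least $j$ edges is at most
$$
	\binom Nk2^{dk}\Big(\frac kN\Big)^j\le(e2^d)^k\Big(\frac kN\Big)^{j-k}.
$$
For $k\le2/\eta_0$ this is at most $C/N$. For $2/\eta_0<k\le\kappa_0N$ we have $j-k\ge1+\eta_0k/2$, so it is at most $2^{-k}k/N$. Summing over $k$ proves the claim for (T1).

For (T2), choose four independent uniform vertices, and expose one after another their paths along the reduced word $w$. At most $4(L+1)$ vertices are visited. As long as a path has met only new vertices, its next step exposes a new value of a permutation. A path that closes up must start or arrive at a vertex already visited. Its conditional probability of closing up is therefore at most $CL^2/N$. Thus the number of fixed points of $w$ has fourth moment at most $CL^8$, and exceeds $\sqrt N$ with probability at most $CL^8/N^2$. There are at most $K^L=\sqrt N$ words.
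\end{proof}

\subsection{A de Finetti inequality}

The point of the next lemma is that its error does not depend on the dimension of either space.

\begin{lem}
\label{lem:definetti}
Let $Y=\sum_{j=1}^nc_j\otimes B_j$, where $c_j,B_j$ are self-adjoint matrices and $\|B_j\|\le1$. Suppose that $\langle u\otimes\xi,Y(u\otimes\xi)\rangle\le a$ for all unit vectors $u,\xi$. Then
$$
	\lmax\bigg(\frac1p\sum_{l=1}^pY_l\bigg)\le a+\frac n{\sqrt p}\sum_{j=1}^n\|c_j\|.
$$
\end{lem}

\begin{proof}
For each of the $2n$ vectors $\omega=\pm ne_j\in\mathbb{R}^n$, put $E_\omega=(1\pm B_j)/2n$. These matrices are positive, they sum to the identity, and $\sum_\omega\omega_jE_\omega=B_j$. Writing $c(t)=\sum_jt_jc_j$ and $\bar\omega=\frac1p\sum_l\omega^l$, we obtain
$$
	\frac1p\sum_lY_l=\sum_{\omega^1,\ldots,\omega^p}c(\bar\omega)\otimes E_{\omega^1}\otimes\cdots\otimes E_{\omega^p}.
$$
For a unit vector $\psi$, the quadratic form of this operator at $\psi$ is thus at most $\EE\lmax(c(\bar\omega))$, where $(\omega^1,\ldots,\omega^p)$ has the law $\langle\psi,(E_{\omega^1}\otimes\cdots\otimes E_{\omega^p})\psi\rangle$.

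Given $\omega^1,\ldots,\omega^{l-1}$, the law of $\omega^l$ has the form $\Tr(\varrho E_\omega)$ for a density matrix $\varrho$. Its conditional mean is $\mu^l=(\Tr\varrho B_j)_j$, so $\lmax(c(\mu^l))\le a$ by assumption. Finally, $\omega^l-\mu^l$ are martingale differences with second moment at most $n^2$. Their average has expected Euclidean norm at most $n/\sqrt p$, and the claim follows.
\end{proof}

\section{Delocalization of outliers}
\label{sec:deloc}

Let $\Pi$ be the spectral projection of $X^0$ for the interval $(\lF+\frac\varepsilon2,\infty)$, viewed as an operator on $\CC^D\otimes\CC^N$. We will estimate it by the polynomials
$$
	h_\ell(t)=\bigg(\frac{t+K}{\lF+\varepsilon/2+K}\bigg)^\ell.
$$
With $\rho=\frac{2K+\varepsilon/4}{2K+\varepsilon/2}<1$, we have
\begin{equation}
\label{eq:h}
	\Pi\le h_\ell(X)^2,\qquad0\le h_\ell\le\rho^\ell\ \text{ on }[-K,\lF+\tfrac\varepsilon4].
\end{equation}
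As $\lF+K\ge K/2$, the coefficients of $h_\ell(X)^2$ in \eqref{eq:expand} satisfy
\begin{equation}
\label{eq:hcoef}
	\sum_w\|c_w\|\le16^\ell.
\end{equation}

\begin{lem}
\label{lem:sparse}
If $\bsig$ is typical and $|V|\le\kappa_0N$, the compression of $X$ to $\CC^D\otimes\CC^V$ has largest eigenvalue at most $\lF+\frac\varepsilon4$.
\end{lem}

\begin{proof}
Fix $\lambda>\lF$ and a vector $v$ supported in $V$. Put $p_x=\langle v_x,G^{-1}v_x\rangle$, so that $0\le p_x\le(\lambda+1)\|v_x\|^2$. For an edge $(x,y)$ with $y=\sigma_ix$, Cauchy--Schwarz and \eqref{eq:schur} give
$$
	2\re\langle v_x,A_iv_y\rangle\le\langle v_x,\Sigma_iv_x\rangle+\langle v_y,G_i^{-1}v_y\rangle
	=\langle v_x,\Sigma_iv_x\rangle+\langle v_y,\Sigma_{i^*}v_y\rangle+p_y.
$$
By symmetry, $p_y$ may be replaced by $\min(p_x,p_y)$. Summing over all edges and using \eqref{eq:schur} again,
$$
	\langle v,Xv\rangle\le\lambda\|v\|^2-\sum_xp_x+\sum_{\text{edges }(x,y)}\min(p_x,p_y).
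$$
The last sum is the integral over $t>0$ of the number of edges spanned by $\{x:p_x>t\}$. By (T1), it is at most $(1+\eta_0)\sum_xp_x$. Hence $\langle v,Xv\rangle\le(\lambda+\eta_0(\lambda+1))\|v\|^2$. Now let $\lambda\downarrow\lF$.
\end{proof}

\begin{cor}
\label{cor:deloc}
For every $\zeta>0$ there exists $\kappa=\kappa(d,\varepsilon,\zeta)>0$ such that $\|\id_V\Pi\|\le\zeta$ whenever $\bsig$ is typical and $|V|\le\kappa N$.
\end{cor}

\begin{proof}
Choose $\ell$ with $\rho^\ell\le\zeta$, and put $\kappa=\kappa_0K^{-\ell}$. Let $X'$ be the compression of $X$ to the $\ell$-neighborhood of $V$, which has at most $\kappa_0N$ vertices. By \eqref{eq:h} and Lemma~\ref{lem:sparse},
$\|\Pi\id_V\|\le\|h_\ell(X)\id_V\|=\|h_\ell(X')\id_V\|\le\rho^\ell$.
\end{proof}

\section{Resampling}
\label{sec:resample}

Fix $\tau_0\in(0,1)$, to be chosen below. Let $m$ be the largest even integer with $m\le\tau_0N$, and put $\tau=m/N$. Independently of $\bsig$, let $T$ be a uniformly random $m$-element subset of $[N]$, and let $\pi$ be a uniformly random permutation of $T$. We extend $\pi$ by the identity outside $T$.

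Given $i\le d$, let $\tilde\bsig$ be obtained from $\bsig$ by replacing $\sigma_i$ with $\tilde\sigma_i=\sigma_i\pi$. Then $\tilde\bsig$ is uniformly distributed and independent of $(T,\pi)$. We denote the objects associated with $\tilde\bsig$ by $\tilde X,\tilde\Pi,\tilde U_w$, and define a positive contraction on $\CC^D\otimes\CC^T$ by
\begin{equation}
\label{eq:Xi}
	\Xi=\tfrac12\,\id_T\big(\tilde\Pi+\tilde U_i\tilde\Pi\tilde U_i^*\big)\id_T.
\end{equation}
On $\CC^T$, let $\sP_\pi e_x=e_{\pi x}$, and let $J$ be the projection onto the constant vectors. For $M\in\mathrm{M}_D(\CC)$, put
\begin{equation}
\label{eq:Y}
	Y_M(\pi)=\Xi^{1/2}\big(M\otimes(\sP_\pi-J)\big)\Xi^{1/2}.
\end{equation}

\begin{prop}
\label{prop:resample}
There exist $\tau_0,c_0\in(0,1)$ depending only on $d,\varepsilon$, and for each pencil a deterministic family $\mathcal M$ of at most $C$ contractions in $\mathrm{M}_D(\CC)$, such that the following holds for $N\ge C$. If $\bsig$ is typical and $\lmax(X^0)\ge\lF+\varepsilon$, then for some $i\le d$,
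$$
	\PP\Big[\max_{M\in\mathcal M}\|Y_M(\pi)\|\ge c_0\,\Big|\,\bsig\Big]\ge\frac12.
$$
\end{prop}

\begin{proof}
Let $v\in\CC^D\otimes1^\perp$ be a unit eigenvector with eigenvalue $\lambda\in[\lF+\varepsilon,K]$. By Lemma \ref{lem:identity}, there exists $i\le d$ such that $f_x^+=f_{x,i}$ and $f_x^-=f_{\sigma_ix,i^*}$ satisfy
$$
	\re\sum_{x\in[N]}\langle f_x^+,M_if_x^-\rangle\ge\frac1d.
$$
Put $\omega(x)=\|v_x\|^2+\|v_{\sigma_ix}\|^2$. Then $\sum_x\omega(x)=2$ and $\|f_x^\pm\|^2\le C\omega(x)$. By Corollary~\ref{cor:deloc}, every set of $o(N)$ vertices has $\omega$-mass $o(1)$. Moreover, $\sum_xf_x^+=0$.

The argument involves a small parameter $\theta\in(0,1)$, which determines $\tau_0$. Until $\theta$ is fixed in the last step, the constants $C$ do not depend on it.

\smallskip
\emph{Step 1: the random set.}
For a function $\phi$ on $[N]$, the sum $\sum_{x\in T}\phi(x)$ has mean $\tau\sum_x\phi(x)$ and variance at most $\tau\sum_x\|\phi(x)\|^2$. Since $\max_x\omega(x)=o(1)$, Chebyshev's inequality shows that with probability $1-o(1)$,
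\begin{equation}
\label{eq:T}
	\re\sum_{x\in T}\langle f_x^+,M_if_x^-\rangle\ge\frac\tau{2d},\qquad
	\omega(T)\le3\tau,\qquad
	\Big\|\sum_{x\in T}f_x^+\Big\|^2\le\sqrt N.
\end{equation}

\smallskip
\emph{Step 2: an outlier vector for the new graph.}
Define $\iota:\CC^D\otimes\CC^N\to\CC^{2D}\otimes\CC^T$ by $(\iota u)_x=(u_x,u_{\tilde\sigma_ix})$, so that $\|\iota\|^2\le2$. Then $(\tilde X-\lambda)v=(\tilde X-X)v=\iota^*\xi$, where
$$
	\xi_x=\big(A_i(v_{\tilde\sigma_ix}-v_{\sigma_ix}),\ A_i^*(v_x-v_{\pi x})\big),\qquad
	\|\xi_x\|^2\le2\omega(x)+2\omega(\pi x).
$$
Let $g(t)=1/\max(\lambda-t,\lambda-\lF-\frac\varepsilon2)$, and put
$$
	\tilde v=v+g(\tilde X)\iota^*\xi=\big(1-(\lambda-\tilde X)g(\tilde X)\big)v.
$$
The function $1-(\lambda-t)g(t)$ vanishes for $t\le\lF+\frac\varepsilon2$. Thus $\tilde v$ lies in the range of $\tilde\Pi$, and $\|\tilde v\|\le C$.

Let $\cG_i$ act coordinatewise on $\CC^{2D}\otimes\CC^T$. By \eqref{eq:edge} and $\tilde\sigma_ix=\sigma_i\pi x$,
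\begin{equation}
\label{eq:exact}
	(\cG_i^{-1}\iota v+\xi)_x=(f_x^+,f_{\pi x}^-)\qquad\text{for }x\in T.
\end{equation}
We next show that $\iota g(\tilde X)\iota^*\xi$ is close to $\cG_i\xi$, so that \eqref{eq:exact} approximates $\cG_i^{-1}\iota\tilde v$.

\smallskip
\emph{Step 3: local approximation.}
The function $g$ is bounded by $2/\varepsilon$ and is $4/\varepsilon^2$-Lipschitz. Hence there is a real polynomial $h$ of degree at most $R=R(d,\varepsilon,\theta)$ with $|h-g|\le\theta$ on $[-K,K]$. We set $\tau_0=\theta^2K^{-R-2}$. Call a word \emph{short} if it is not $e$ and has length at most $R+2$.

Let $I$ be the set of $x\in T$ that some short word maps into $T$ under the action of $\bsig$, and let $B=I\cup\pi^{-1}I$. We claim that no short word maps a point $x\in T\setminus B$ into $T$ under the action of $\tilde\bsig$. Otherwise, take such a word of minimal length. The interior vertices of its path lie outside $T$. The path can therefore use a modified edge only in a first step $g_i$ or a last step $g_i^{-1}$. Replacing the corresponding endpoints by their images under $\pi$ gives a path for $\bsig$, with the same word, from $x$ or $\pi x$ to $T$. This contradicts $x\notin B$.

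By this claim and \eqref{eq:expand}, the row and column of $\iota h(\tilde X)\iota^*$ indexed by $x\in T\setminus B$ vanish off the diagonal, and the diagonal entry is the block of $h(\XF)$ on the edge $(e,g_i)$. This block is within $\theta$ of $\cG_i$, because $g(\XF)=(\lambda-\XF)^{-1}$. Consequently,
\begin{equation}
\label{eq:local}
	\|\iota g(\tilde X)\iota^*\xi-\cG_i\xi\|\le C\theta\|\xi\|+C\|\id_B\xi\|.
\end{equation}
On the event \eqref{eq:T}, we have $\|\xi\|^2\le12\tau$, and averaging over $\pi$ gives
$$
	\EE_\pi\|\id_B\xi\|^2\le4\omega(I)+4\omega(T)\frac{|I|}m\le4\omega(I)+\frac{12|I|}N.
$$
By (T2), only $o(N)$ vertices are fixed by a short word. Each of these lies in $I$ with probability at most $\tau$, and every other vertex does so with probability at most $K^{R+2}\tau^2\le\theta^2\tau$. The expectation of the right-hand side over $T$ is thus at most $C\theta^2\tau+o(1)$.

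Write $\cG_i^{-1}\iota\tilde v=(\tilde f^+,\tilde f^-)$. By Markov's inequality, \eqref{eq:exact}, and \eqref{eq:local}, with probability at least $\frac12$ we have both \eqref{eq:T} and
\begin{equation}
\label{eq:approx}
	\sum_{x\in T}\big(\|\tilde f_x^+-f_x^+\|^2+\|\tilde f_x^--f_{\pi x}^-\|^2\big)\le C\theta^2\tau.
\end{equation}

\smallskip
\emph{Step 4: conclusion.}
The matrix $\sP_\pi$ maps $(f_{\pi x}^-)_{x\in T}$ to $(f_x^-)_{x\in T}$. These vectors and $(f_x^+)_{x\in T}$ have norm at most $C\sqrt\tau$, and $\|J(f_x^+)_{x\in T}\|=o(1)$. Therefore \eqref{eq:T} and \eqref{eq:approx} yield
$$
	\big|\langle\tilde f^+,(M_i\otimes(\sP_\pi-J))\tilde f^-\rangle\big|\ge\frac\tau{2d}-C\theta\tau-o(1)\ge\frac\tau{4d},
$$
where we now fix $\theta$ sufficiently small.

Each of $\tilde f^\pm$ is a combination of $\id_T\tilde v$ and $\id_T\tilde U_i\tilde v$, whose coefficients are blocks of $\cG_i^{-1}$. By \eqref{eq:Xi}, both of these vectors have the form $\Xi^{1/2}u$ with $\|u\|\le\sqrt2\|\tilde v\|\le C$. It follows that $\|Y_{M(\lambda)}(\pi)\|\ge1/C$, where $M(\lambda)$ is one of four products of $M_i$ with blocks of $\cG_i^{-1}$. By Lemma \ref{lem:identity}, these products are bounded and Lipschitz in $\lambda$, with constants at most $C$. We obtain $\mathcal M$ by letting $i$ range over $[d]$ and $\lambda$ over a sufficiently fine net of $[\lF+\varepsilon,K]$, and rescaling.
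\end{proof}

\section{Master inequalities for compressions I}
\label{sec:masterI}

In this section and the next, $m$ is even, $\Xi$ is any deterministic positive contraction on $\CC^D\otimes\CC^m$, $M$ is a contraction, and $\pi$ is uniform in $\mathbf{S}_m$. We define $Y=Y_M(\pi)$ by \eqref{eq:Y}. We fix an integer $1\le p\le m/4$ and $\zeta\in(0,1)$, and assume that
\begin{equation}
\label{eq:flat}
	\|\id_V\Xi^{1/2}\|\le\zeta\qquad\text{for all }V\subseteq[m]\text{ with }|V|\le2p.
\end{equation}

\begin{thm}
\label{thm:masterI}
For $1\le k\le p$, we have $\EE\|Y\|^{2k}\le2Dm\,(4\zeta)^{2k}$.
\end{thm}

Equip $\mathbf{S}_m$ with the uniform probability measure. Let $\cL_{\le j}\subseteq L^2(\mathbf{S}_m)$ be the span of the products of at most $j$ of the functions $\chi_{yx}(\pi)=1_{\pi x=y}$. We use the same notation for vector-valued functions.

Let $H$ be the operator of pointwise multiplication by $\big(\begin{smallmatrix}0&Y\\Y^*&0\end{smallmatrix}\big)$. It is a self-adjoint contraction that maps $\cL_{\le j}$ into $\cL_{\le j+1}$. Moreover,
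\begin{equation}
\label{eq:trace}
	\EE\|Y\|^{2k}\le\sum_\varphi\|H^k\varphi\|^2,
\end{equation}
where $\varphi$ ranges over an orthonormal basis of $\CC^{2Dm}$, viewed as constant functions. Theorem \ref{thm:masterI} is therefore a consequence of the following lemma.

\begin{lem}
\label{lem:lowdeg}
The compression of $H$ to $\cL_{\le p}$ has norm at most $4\zeta$.
\end{lem}

\begin{proof}
Let $f',g'\in\cL_{\le p}$ be $\CC^D\otimes\CC^m$-valued functions of norm one. Put $f=\Xi^{1/2}f'$ and $g=\Xi^{1/2}g'$. Let $z$ be uniform in $[m]$ and independent of $\pi$, and let $t_{xz}$ be the transposition of $x$ and $z$. We first claim that
\begin{equation}
\label{eq:dirichlet}
	\sum_x\EE\|f_x(\pi)-f_x(\pi t_{xz})\|^2\le4\zeta^2,\qquad
	\sum_y\EE\|g_y(\pi)-g_y(t_{yz}\pi)\|^2\le4\zeta^2.
\end{equation}

Fix a perfect matching of $[m]$, and let $\bar x$ be the partner of $x$. Its $m/2$ transpositions commute. Under their action by right multiplication, $f'$ has an orthogonal decomposition $\sum_Sf'_S$, where $f'_S$ is odd under the transpositions in $S$ and even under the others. A product of at most $p$ functions $\chi_{yx}$ is invariant under all but $p$ of the transpositions. Hence only sets with $|S|\le p$ occur. If $V(S)$ is the set of points moved by $S$, then by \eqref{eq:flat},
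$$
	\sum_x\EE\|f_x(\pi)-f_x(\pi t_{x\bar x})\|^2=4\sum_S\|\id_{V(S)}\Xi^{1/2}f'_S\|^2\le4\zeta^2.
$$
Averaging over the matching gives the first bound in \eqref{eq:dirichlet}. The second follows in the same way using left multiplication.

Now observe that
\begin{align*}
	\langle g,(M\otimes\sP_\pi)f\rangle&=\sum_x\EE\langle g_{\pi x}(\pi),Mf_x(\pi)\rangle,\\
	\langle g,(M\otimes J)f\rangle&=\sum_x\EE\langle g_{\pi x}(\pi t_{xz}),Mf_x(\pi t_{xz})\rangle,
\end{align*}
where the second identity follows by the change of variables $\pi\mapsto\pi t_{xz}$. Since $\pi t_{xz}=t_{\pi x,\pi z}\pi$, Cauchy--Schwarz and \eqref{eq:dirichlet} bound the difference by $4\zeta$. This difference is $\langle g',Yf'\rangle$.
\end{proof}

\section{Master inequalities for compressions II}
\label{sec:masterII}

We now obtain the same bound for moments of much higher order. Suppose, in addition to \eqref{eq:flat}, that
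$$
	\Xi\le Z=\sum_rc_r\otimes W_r,\qquad c_r\in\mathrm{M}_D(\CC),\quad W_r\in\mathrm{M}_m(\CC).
$$
Write $\tr_mZ=\frac1m\sum_r(\Tr W_r)c_r$, and suppose that $0<\eta\le1$ satisfies
\begin{equation}
\label{eq:eta}
	\|\tr_mZ\|+\bigg\|\frac1m\sum_{l=1}^m\Xi_l\bigg\|^{1/2}\sum_r\|c_r\|\|W_r\|\le\frac{\eta^2}{36}.
\end{equation}

\begin{thm}
\label{thm:masterII}
If $k\ge1$ and $\eta^p\le(\zeta/2)^k$, then $\EE\|Y\|^{2k}\le8Dm\,(4\zeta)^{2k}$.
\end{thm}

Let $Q_j$ be the projection onto $\cL_j=\cL_{\le j}\ominus\cL_{\le j-1}$. The main step is to show that $\|Q_{j+1}HQ_j\|\le\eta$ for $j<p$. We first prove the analogous bound on Fock space, and then transfer it to the symmetric group.

\subsection{Creation operators}

Let $\mathcal P_j$ be the space of homogeneous polynomials of degree $j$ in variables $(z_{yx})_{x,y\in[m]}$. We give it the inner product in which the monomials are orthogonal and $\|z^\alpha\|^2=\alpha!$. Let $a_{yx}^*$ be multiplication by $z_{yx}$; its adjoint $a_{yx}$ is $\partial/\partial z_{yx}$. We identify $\mathcal P_j$ isometrically with the symmetric subspace of $(\CC^m\otimes\CC^m)^{\otimes j}$. With $E_{yx}$ denoting the matrix units, we then have on $\mathcal P_j$
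\begin{equation}
\label{eq:ccr}
	a_{y'x'}a_{yx}^*=\delta_{yy'}\delta_{xx'}+\sum_{l=1}^j(E_{yy'}\otimes E_{xx'})^{(l)},
\end{equation}
where the superscript indicates the tensor factor. Define
$$
	\mathcal A_0=\sum_{x,y}E_{yx}\otimes a_{yx}^*,\qquad\mathcal A=\Xi^{1/2}M\mathcal A_0\,\Xi^{1/2}
$$
as operators from $\CC^D\otimes\CC^m\otimes\mathcal P_j$ to $\CC^D\otimes\CC^m\otimes\mathcal P_{j+1}$.

\begin{lem}
\label{lem:fock}
For $j\le m$, we have $\|\mathcal A\|\le\eta\sqrt m/6$.
\end{lem}

\begin{proof}
The $l$th tensor factor has a $y$-component and an $x$-component. For $W\in\mathrm{M}_m(\CC)$, equation \eqref{eq:ccr} gives
$$
	\mathcal A_0^*W\mathcal A_0=\Tr W+\sum_{l=1}^jW^{\top(l)}F_l.
$$
Here $W^{\top(l)}$ is the transpose of $W$ acting on the $l$th $y$-component, and $F_l$ exchanges the distinguished copy of $\CC^m$ with the $l$th $x$-component. Let $\psi$ be a unit vector, and put $\psi_r=M^*c_r^*M\Xi^{1/2}\psi$. Since $\Xi\le Z$,
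$$
	\|\mathcal A\psi\|^2\le m\|\tr_mZ\|+\sum_r\bigg|\sum_{l=1}^j\langle\psi_r,W_r^{\top(l)}F_l\,\Xi^{1/2}\psi\rangle\bigg|.
$$
Let $\Xi_l$ act on $\CC^D$ and the $l$th $x$-component. Then $F_l\Xi^{1/2}=\Xi_l^{1/2}F_l$, and $\Xi_l$ commutes with $W_r^{\top(l)}$. The inner sum is therefore bounded in absolute value by
$$
	\|W_r\|\sum_{l=1}^j\|\Xi_l^{1/2}\psi_r\|\le\|W_r\|\sqrt j\,\bigg\|\sum_{l=1}^j\Xi_l\bigg\|^{1/2}\|c_r\|.
$$
As $j\le m$ and $\Xi\ge0$, the conclusion follows from \eqref{eq:eta}.
\end{proof}

\subsection{Transfer to the symmetric group}

We use two standard facts about the irreducible representations $V_\mu$ of $\mathbf{S}_m$; see \cite{Sag01}. The first is the branching rule: $V_\mu\otimes\CC^m$ is the direct sum of the $V_{\mu'}$ over all ways of obtaining $\mu'$ from $\mu$ by removing a box and then adding a box. The second is the hook length formula: $\dim V_\mu$ equals $m!$ divided by the product of the hook lengths of $\mu$.

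The space $\cL_{\le j}$ consists of the matrix coefficients of $(\CC^m)^{\otimes j}$. By the branching rule, $\cL_j$ is the sum of the isotypic components of $L^2(\mathbf{S}_m)$ indexed by the partitions $\mu=(m-j,\nu)$ with $|\nu|=j$. For $j\le m/2$, such a $V_\mu$ occurs in $(\CC^m)^{\otimes j}$ with multiplicity $\dim V_\nu$, since each of the $j$ steps must move a box out of the first row.

\begin{lem}
\label{lem:raise}
For $0\le j<p$, we have $\|Q_{j+1}HQ_j\|\le\eta$.
\end{lem}

\begin{proof}
It suffices to bound $Y^+=Q_{j+1}YQ_j$. Indeed, $Y^*$ has the same form as $Y$ after the substitution $\pi\mapsto\pi^{-1}$, which preserves each $\cL_j$. Note that $J$ does not contribute to $Y^+$.

Define $\mathrm{ev}_j:\mathcal P_j\to\cL_j$ by substituting $z_{yx}=\chi_{yx}$ and applying $Q_j$. As multiplication by $\chi_{yx}$ raises the degree by at most one,
\begin{equation}
\label{eq:intertwine}
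	Q_{j+1}\chi_{yx}\,\mathrm{ev}_j=\mathrm{ev}_{j+1}\,a_{yx}^*.
\end{equation}
The reproducing kernel of $\mathcal P_j$ is $\langle z,z'\rangle^j/j!$. Thus $\mathrm{ev}_j\mathrm{ev}_j^*$ is the restriction to $\cL_j$ of convolution with $\mathrm{fix}(\pi)^j/j!$, and $\mathrm{fix}^j$ is the character of $(\CC^m)^{\otimes j}$. On the component $\mu=(m-j,\nu)$, this operator is multiplication by
$$
	\gamma_\mu=\frac{\dim V_\nu}{j!\,\dim V_\mu}=\frac1{m!}\prod_{t=1}^{m-j}(m-j-t+1+\nu_t^\top),
$$
where $\nu_t^\top$ is the length of the $t$th column of $\nu$, and we used the hook length formula.

Let $\gamma$ be the operator that multiplies each component by $\gamma_\mu$. Then $\mathrm{ev}_j=\gamma^{1/2}\mathcal V_j$ with $\mathcal V_j\mathcal V_j^*=Q_j$. By \eqref{eq:intertwine},
$$
	Y^+=\gamma^{1/2}\mathcal B\gamma^{-1/2},\qquad\mathcal B=\mathcal V_{j+1}\mathcal A\mathcal V_j^*,\qquad\|\mathcal B\|\le\|\mathcal A\|.
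$$

By the branching rule, the block of $Y^+$ from $\mu$ to $\mu'$ vanishes unless $\mu'$ is obtained by moving a box out of the first row of $\mu$. The same is then true of $\mathcal B$. For such a pair, we compare the products that define $\gamma_\mu$ and $\gamma_{\mu'}$. The factors with $t>j+1$ contribute $(m-2j-1)!$ and $(m-2j-2)!$, respectively. Each of the other $j+1\le m/4$ factors of $\gamma_\mu$ is at least $m/2$, and decreases by at most one in $\gamma_{\mu'}$. Since $(1-\frac2m)^{m/4}\ge\frac12$, we obtain
$$
	\frac1{2m}\le\frac{\gamma_{\mu'}}{\gamma_\mu}\le\frac2m.
$$

Put $n(\mu)=\lfloor\log_2(m^j\gamma_\mu)\rfloor$ on $\cL_j$ and $n(\mu')=\lfloor\log_2(m^{j+1}\gamma_{\mu'})\rfloor$ on $\cL_{j+1}$. When the components are grouped by the value of $n$, the operator $\mathcal B$ is block tridiagonal. Conjugation by $\gamma^{1/2}$ multiplies the norm of each block on these three diagonals by at most $2m^{-1/2}$. Hence $\|Y^+\|\le6m^{-1/2}\|\mathcal A\|$, and Lemma \ref{lem:fock} completes the proof.
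\end{proof}

\subsection{Proof of Theorem \ref{thm:masterII}}

Let $\Lambda=\sum_j\eta^{-\min(j,p)}Q_j$. The operator $H$ is block tridiagonal with respect to the spaces $\cL_j$. By Lemma \ref{lem:raise}, every block of $\Lambda H\Lambda^{-1}$ has norm at most one, so $\|\Lambda H\Lambda^{-1}\|\le3$.

Let $Q=\sum_{j<p}Q_j$, and let $\varphi$ be a constant function of norm one. We decompose
$$
	H^k\varphi=(QH)^k\varphi+\sum_{r=1}^kH^{k-r}(1-Q)H(QH)^{r-1}\varphi.
$$
The first term has norm at most $(4\zeta)^k$ by Lemma \ref{lem:lowdeg}. Since $\Lambda\varphi=\varphi$ and $\Lambda$ commutes with $Q$, the $r$th term of the sum has norm at most
$$
	\eta^p\|\Lambda H(QH)^{r-1}\varphi\|\le\eta^p3^r.
$$
Thus $\|H^k\varphi\|\le(4\zeta)^k+k(3\zeta/2)^k\le2(4\zeta)^k$, and we conclude by \eqref{eq:trace}.\qed

\section{Strong convergence of random permutation matrices}
\label{sec:proof}

The upper bound in Theorem \ref{thm:main} reduces to the following statement.

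\begin{thm}
\label{thm:pencil}
There exists $\delta=\delta(d,\varepsilon)>0$ such that every pencil of dimension $D\le e^{\delta N\log N}$ satisfies $\PP[\lmax(X^0)\ge\lF+\varepsilon]\le C/N$.
\end{thm}

We prove it first for $D\le e^{\delta N}$, and then use that case to obtain the full range. Let $\tau_0,c_0$ be as in Proposition \ref{prop:resample}. Put $\zeta=c_0/12$, take $\kappa$ from Corollary \ref{cor:deloc}, and set
$$
	p=\lfloor\min(\kappa N/2,m/4)\rfloor,\qquad k=\lceil\log(DN^2)\rceil.
$$
Note that $p\ge N/C$. If $\tilde\bsig$ is typical, then Corollary \ref{cor:deloc} shows that the operator $\Xi$ in \eqref{eq:Xi} satisfies \eqref{eq:flat} for every $i$ and $T$.

\begin{lem}
\label{lem:reduce}
Let $\Omega$ be a set of tuples with $\PP[\bsig\notin\Omega]\le C/N$. Suppose that
\begin{equation}
\label{eq:goal}
	\EE_\pi\|Y_M(\pi)\|^{2k}\le8Dm\,(4\zeta)^{2k}
\end{equation}
for every fixed $\tilde\bsig\in\Omega$, all $i,T$, and all contractions $M$. Then
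$$
	\PP[\lmax(X^0)\ge\lF+\varepsilon]\le C/N.
$$
\end{lem}

\begin{proof}
By Lemma \ref{lem:typical} and Proposition \ref{prop:resample}, the probability in question is at most
$$
	\frac CN+2\sum_{i=1}^d\PP\Big[\max_{M\in\mathcal M}\|Y_M(\pi)\|\ge c_0\Big].
$$
For each $i$, the tuple $\tilde\bsig$ is uniform, and $\pi$ is a uniform permutation of $T$ conditionally on $(\tilde\bsig,T)$. By Markov's inequality, each term in the sum is at most
$\PP[\bsig\notin\Omega]+8|\mathcal M|Dm\,9^{-k}\le C/N$.
\end{proof}

\subsection{Exponential dimension}
\label{sec:stage1}

If $\log D\le\delta N$ with $\delta$ sufficiently small, then $k\le p$. Theorem \ref{thm:masterI} gives \eqref{eq:goal} with $\Omega$ the set of typical tuples. This proves the conclusion of Theorem \ref{thm:pencil} in the range $D\le e^{\delta N}$, for every $\varepsilon$ and a suitable $\delta=\delta(d,\varepsilon)$.

\subsection{A second property of the outlier space}

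Now fix a pencil of arbitrary dimension. Let $\mathcal X$ be the set of all pencils $X'$ of dimension at most $N^{1/3}$ with $\lmax(\XF')\le\lF$. Let $\Omega$ be the set of typical tuples for which
\begin{equation}
\label{eq:small}
	\lmax(X'^{\,0})\le\lF+\tfrac\varepsilon4\qquad\text{for all }X'\in\mathcal X.
\end{equation}

\begin{lem}
\label{lem:Omega}
We have $\PP[\bsig\notin\Omega]\le C/N$.
\end{lem}

\begin{proof}
There is a subset of $\mathcal X$ of cardinality at most $e^{CN^{2/3}}$ that approximates the coefficients of every member of $\mathcal X$ to within $\varepsilon/8K$ in norm. The direct sum of its members is a pencil of dimension at most $e^{CN^{2/3}}$, and the spectrum of its limiting operator is bounded above by $\lF$. Apply the result of section \ref{sec:stage1} to this pencil, with $\varepsilon/8$ in place of $\varepsilon$, and use Lemma \ref{lem:typical}.
\end{proof}

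\begin{lem}
\label{lem:monogamy}
There exists $b=b(d,\varepsilon)\in(0,\frac14]$ such that, for $N\ge C$ and $\bsig\in\Omega$,
$$
	\bigg\|\frac1N\sum_{l=1}^N\Pi_l\bigg\|\le N^{-b}.
$$
\end{lem}

\begin{proof}
Let $\ell$ be the largest integer with $(16K^2)^\ell\le N^{1/8}$. Fix unit vectors $u\in\CC^D$ and $\xi\in1^\perp$. The images of $u$ under products of at most $\ell$ coefficients $A_j$ span a subspace of dimension at most $(K+1)^\ell\le N^{1/3}$. Compressing the coefficients to this subspace gives a pencil $X'$. It belongs to $\mathcal X$, since $\XF'$ is a compression of $\XF$. By \eqref{eq:small} and \eqref{eq:h},
$$
	\|h_\ell(X)(u\otimes\xi)\|=\|h_\ell(X')(u\otimes\xi)\|\le\rho^\ell.
$$

Let $P_0$ be the projection onto $1^\perp$, and put $Y=h_\ell(X)^2P_0$. Then $\Pi\le Y$, and the quadratic form of $Y$ is at most $\rho^{2\ell}$ on unit product vectors. We expand $Y$ by \eqref{eq:expand} and split each factor into real and imaginary parts. By \eqref{eq:hcoef}, this puts $Y$ in the form required by Lemma \ref{lem:definetti}, with $n\le2K^{2\ell}$ and $\sum_j\|c_j\|\le2\cdot16^\ell$. The norm in the statement is therefore at most $\rho^{2\ell}+4N^{-3/8}$.
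\end{proof}

\subsection{The full range}

\begin{proof}[Proof of Theorem \ref{thm:pencil}]
Fix $\tilde\bsig\in\Omega$, $i$, and $T$. We verify the hypotheses of Theorem~\ref{thm:masterII}. Let $\ell$ be the largest integer with $(16K^2)^\ell\le N^{b/8}$, and write $h_\ell(\tilde X)^2=\sum_{|w|\le2\ell}c_w\otimes\tilde U_w$. By \eqref{eq:h} and \eqref{eq:Xi},
$$
	\Xi\le Z=\sum_{|w|\le2\ell}c_w\otimes W_w,\qquad
	W_w=\tfrac12\,\id_T\big(\tilde U_w+\tilde U_i\tilde U_w\tilde U_i^*\big)\id_T.
$$
Here $\|W_w\|\le1$, and $\sum_w\|c_w\|\le N^{b/8}$ by \eqref{eq:hcoef}. Moreover, $\|c_e\|\le\|h_\ell(\XF)\|^2\le\rho^{2\ell}$. Since $2\ell\le L$, property (T2) gives $|\Tr W_w|\le\sqrt N$ for $w\ne e$. Thus
$$
	\|\tr_mZ\|\le\rho^{2\ell}+N^{b/8}\frac{\sqrt N}m.
$$

Next, the norm of $\sum_{l\le m}\tilde\Pi_l$ is unchanged when every tensor factor is conjugated by $\tilde U_i$, and does not increase when every factor is compressed to $\CC^T$. Lemma~\ref{lem:monogamy} therefore yields
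$$
	\bigg\|\frac1m\sum_{l=1}^m\Xi_l\bigg\|\le\frac{N^{1-b}}m.
$$
As $m\ge N/C$ and $\ell\ge(\log N)/C$, we conclude that \eqref{eq:eta} holds for large $N$ with $\eta=N^{-b'}$, where $b'=b'(d,\varepsilon)>0$.

The remaining hypothesis of Theorem \ref{thm:masterII} reads $b'p\log N\ge k\log(2/\zeta)$. Since $p\ge N/C$, it holds when $\log D\le\delta N\log N$ and $\delta$ is sufficiently small. This proves \eqref{eq:goal}, and the theorem follows from Lemmas \ref{lem:reduce} and \ref{lem:Omega}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume that $\|P(\bs)\|=1$. Apply Theorem \ref{thm:pencil} and Lemmas \ref{lem:typical} and \ref{lem:lower}, with accuracy $\varepsilon'$, to the pencil provided by Lemma \ref{lem:lin}. The factor $C'$ in its dimension is absorbed by halving $\delta$.
\end{proof}

\section{Optimality}
\label{sec:opt}

Up to relabeling, one permutation and a small fraction of a second can be described by a small multiple of $N\log N$ bits. We include every such description among the coefficients.

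\begin{proof}[Proof of Theorem \ref{thm:opt}]
Put $n=\lfloor\delta N/2\rfloor$ and $\theta=(\delta/12)^3$. Let $\alpha$ range over representatives of the conjugacy classes of $\mathbf{S}_N$, and let $\beta$ range over the injections $[n]\to[N]$. Define contractions on $\CC^N$ by $(B_\alpha u)_x=u_{\alpha x}$ and $(B_\beta u)_x=1_{x\le n}u_{\beta x}$, and let
$$
	P=\bigoplus_{\alpha,\beta}\Big(B_\alpha\otimes g_1+B_\alpha^*\otimes g_1^{-1}+\theta B_\beta\otimes g_2+\theta B_\beta^*\otimes g_2^{-1}\Big).
$$
Its coefficients have dimension at most $N2^NN^n$, which is at most $e^{\delta N\log N}$ for large~$N$.

Given any $\bsig$, choose $\gamma\in\mathbf{S}_N$ so that $\alpha=\gamma^{-1}\sigma_1\gamma$ is one of the representatives. Let $\beta$ be the restriction of $\gamma^{-1}\sigma_2\gamma$ to $[n]$. In the corresponding summand of $P(U_1,\ldots,U_d)$, the unit vector $N^{-1/2}\sum_xe_x\otimes e_{\gamma x}$ has quadratic form $2+2\theta n/N$. Its component orthogonal to $\CC^N\otimes1^\perp$ has squared norm $1/N$. For large $N$, it follows that
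$$
	\|P(\bS^N)\|\ge2+\frac{2\theta n}N-\frac4N\ge2+\frac{3\theta\delta}4.
$$

On the other hand, as the matrices $B_\alpha,B_\beta$ are contractions, $\|P(\bs)\|$ is at most the norm of $s_1+s_1^*+\theta(s_2+s_2^*)$, which we may compute on $\mathbf{F}_2$. Root the tree at $e$, and put $r=\theta^{2/3}$. On the edge from a parent $x$ to a child $y$, we use
$$
	2|v_xv_y|\le t|v_x|^2+t^{-1}|v_y|^2,
$$
with $t=1-r$ for edges labeled $g_1^{\pm1}$ and $t=\theta/2r$ for edges labeled $g_2^{\pm1}$. The total weight of a vertex is then
$$
	2+\frac{r^2}{1-r}+r^2,\qquad2+\frac{r^2}2,\qquad\text{or}\qquad2-2r+r^2,
$$
according as it is joined to its parent by $g_1^{\pm1}$, is joined to its parent by $g_2^{\pm1}$, or is the root. Hence $\|P(\bs)\|\le2+3r^2=2+\theta\delta/4$. The ratio of the two norms is at least $1+\theta\delta/6\ge1+10^{-5}\delta^4$.
\end{proof}

\appendix

\section{Lower bounds}
\label{sec:lower}

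The lower bound holds for coefficients of every dimension, as was shown by Bordenave and Collins \cite[Theorem 1.6]{BC24}. We include a short proof of the form that we use.

\begin{lem}
\label{lem:lower}
If $N\ge C$ and $\bsig$ is typical, then $\lmax(X^0)\ge\lF-\varepsilon$ for every pencil.
\end{lem}

\begin{proof}
Let $r=\lceil2d/\varepsilon\rceil$. Fix an end of the tree, and let the height increase by one along each edge directed toward that end. For $t\in\mathbb{Z}/r\mathbb{Z}$, let $X_t$ be obtained from $\XF$ by deleting the edges whose lower endpoint has height $t$ modulo $r$. Then
$$
	\frac1r\sum_tX_t=\XF-\frac{\XF-A_0}r,
$$
so $\lmax(X_t)\ge\lF-\varepsilon$ for some $t$. Each $X_t$ is a direct sum of compressions of $\XF$ to subtrees that are contained in balls of radius $r$. By translation invariance, there is a unit vector $v$ supported in $\{|g|\le r\}$ with $\langle v,\XF v\rangle\ge\lF-\varepsilon$.

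By (T2), we can choose $x,x'\in[N]$ at distance greater than $2r+1$ that are not fixed by any $w\ne e$ with $|w|\le2r+1$. Place $v_g$ at the vertex $gx$ and $-v_g$ at the vertex $gx'$, for $|g|\le r$. The resulting vector lies in $\CC^D\otimes1^\perp$ and has Rayleigh quotient $\langle v,\XF v\rangle$.
\end{proof}

\end{document}
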